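\documentclass[reqno,12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Ehyp}{{\bf E}_{\rm hyp}}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\Laur}{\C[z,1/z]}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
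\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}

\begin{document}

\title{Siegel's problem in order three,\\ for $E$-functions and for their values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Siegel asked whether every $E$-function is a polynomial in hypergeometric $E$-functions. This is true up to order two (Gorelov) and false in order three (Fres\'an and Jossen). We determine exactly which $E$-functions of order three are hypergeometric. In the irreducible case this answers a question of Fres\'an and Jossen. In the reducible case it shows that counterexamples already occur among inhomogeneous equations of order two. We prove the same dichotomy for values. For instance $\int_0^1e^tJ_0(t)\,dt$ and $\sum_n A_n/n!$, where $A_n$ are Ap\'ery's numbers for $\zeta(2)$, are transcendental over the field generated by all values of hypergeometric $E$-functions at algebraic points.
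\end{abstract}

\section{Introduction}

A power series $f(z)=\sum_{n\ge0}a_nz^n/n!$ with algebraic coefficients is an $E$-function if it satisfies a non-zero linear differential equation over $\Qbar(z)$, and if the Galois conjugates of $a_n$ and the least common denominator of $a_0,\ldots,a_n$ grow at most exponentially with $n$. We write $L_f$ for the monic operator of least order that annihilates $f$; its order is the {\em order} of $f$. Siegel's basic examples \cite{siegel} are the series
\begin{equation}\label{eqhyp}
\sum_{n=0}^\infty\frac{(a_1)_n\cdots(a_p)_n}{(b_1)_n\cdots(b_q)_n}\,\lambda^nz^{(q-p)n},
\end{equation}
where $0\le p<q$, $a_i\in\Q$, $b_j\in\Q\setminus\Z_{\le0}$, $\lambda\in\Qbar^\times$ and $(a)_n=a(a+1)\cdots(a+n-1)$. Let $\calH$ be the $\Qbar[z,1/z]$-algebra they generate. We call an $E$-function {\em hypergeometric} if it belongs to $\calH$.

\bigskip

Siegel asked whether all $E$-functions arise in this way \cite[p.~58]{siegel49}. Gorelov \cite{gorelov04} proved that they do in order at most two. Fischler and Rivoal \cite{FRsiegel} gave strong evidence against a positive answer in general, and Fres\'an and Jossen \cite{FJ} found a counterexample coming from an irreducible equation of order three. At the end of their introduction they leave open the problem of finding necessary and sufficient conditions for such an equation to be hypergeometric. Their method does not apply to reducible equations. In particular the case of inhomogeneous equations of order two, studied by Gorelov \cite{gorelov05}, has remained open as far as we know.

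Siegel introduced $E$-functions for the sake of their values, so his question also has a numerical form. Let $\EE$ be the ring of values of $E$-functions at algebraic points, and let $\Ehyp$ be the $\Qbar$-subalgebra generated by the values of the series \eqref{eqhyp}. Is $\Ehyp$ equal to $\EE$?

In this paper we solve Siegel's problem completely in order three, for functions and for values. We state the numerical consequences first.

\begin{theo}\label{th1}
The ring $\EE$ has infinite transcendence degree over $\Ehyp$. More precisely, the numbers $\int_0^1e^{mt}J_0(t)\,dt$, for $m=1,2,\ldots$, are algebraically independent over $\Ehyp$. Each of the following elements of $\EE$ is also transcendental over $\Ehyp$:
\begin{itemize}
\item[$\bullet$] $\displaystyle\sum_{n=0}^\infty\frac1{n!}\sum_{k=0}^n\binom nk^2\binom{n+k}k$ and $\displaystyle\sum_{n=0}^\infty\frac1{n!}\sum_{k=0}^n\binom nk^3$,
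\item[$\bullet$] $\displaystyle\iint_{0\le y\le x\le1}e^{-x^2-2y^2}\,dx\,dy$,
\item[$\bullet$] $f(1)$, where $f$ is the power series such that $zf''+(1-6z)f'+(z-3)f=1$ and $f(0)=0$.
\end{itemize}
\end{theo}

The last example shows that Siegel's question has a negative answer for inhomogeneous equations of order two.

\bigskip

The classification needs some vocabulary, made precise in \S\ref{secsys}. The operator $L_f$ defines a differential system over $\C(z)$. Its formal solutions at infinity involve exponentials $e^{\rho z}$, and the algebraic numbers $\rho$ are its {\em rates}. A {\em twist} of a system $M$ is a system $M\otimes z^ae^{\rho z}$ with $a\in\Q$ and $\rho\in\Qbar$. We denote by $M^*$ the dual of $M$, and by $\zeta^*M$ its pull-back under $z\mapsto\zeta z$. The {\em constituents} of $M$ are its composition factors.

\begin{theo}\label{th2}
Let $f$ be an $E$-function of order three, and let $M$ be the system of $L_f$. Then $f$ is hypergeometric, except in the following cases.
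\begin{itemize}
\item[{\rm(I)}] $M$ is irreducible, its three rates are distinct, $M^*$ is not a twist of $M$, and no twist $M'$ of $M$ satisfies $\zeta^*M'\simeq M'$ with $\zeta$ a root of unity of order $2$ or $3$.
\item[{\rm(II)}] $M$ is indecomposable with constituents $S$ and $\chi$ of ranks $2$ and $1$, and the system $V=S\otimes\chi^{-1}$ has non-zero rates and satisfies $(-1)^*V\not\simeq V$.
\item[{\rm(III)}] $M$ has a unique composition series, its successive constituents $\chi_1,\chi_2,\chi_3$ have rank $1$ and distinct rates, and $\chi_1\otimes\chi_3\not\simeq\chi_2\otimes\chi_2$.
\end{itemize}
In these three cases $f$ is transcendental over $\calH$. Moreover $L_f$ has a unique monic irreducible right factor, and $f(\alpha)$ is transcendental over $\Ehyp$ for every $\alpha\in\Qbar^\times$ which is not a singularity of this factor.
\end{theo}

An irreducible $M$ is of type (I) as soon as its rates are distinct and form neither an arithmetic progression nor an equilateral triangle. The criterion of \cite{FJ} requires them to be non-collinear, so it never applies when they are real, as in the first two sums of Theorem~\ref{th1}. The question of Fres\'an and Jossen is answered, in the form in which they ask it, in Corollary~\ref{coroFJ}.

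\bigskip

Two parts of the classification extend to higher orders. We call an irreducible system $V$ {\em polygonal} if, for some $k\ge1$, its non-zero rates are simple and form one orbit under the group $\mu_k$ of $k$-th roots of unity, and $\zeta^*V\simeq V$ for all $\zeta\in\mu_k$.

\begin{theo}\label{th3}
Let $f$ be an $E$-function of order $n\ge3$, and let $M$ be the system of $L_f$.
\begin{itemize}
\item[$(i)$] If $M$ is indecomposable with constituents $S$ and $\chi$ of ranks $n-1$ and $1$, then $f$ is hypergeometric if and only if $S\otimes\chi^{-1}$ is polygonal.
\item[$(ii)$] If $n\neq4$ and the differential Galois group of $M$ contains $\SL_n$, then $f$ is hypergeometric if and only if some twist of $M$ is polygonal.
\end{itemize}
When $f$ is not hypergeometric, the last two sentences of Theorem~\ref{th2} hold for $f$.
\end{theo}

Our approach is to look for elements of the Lie algebra of the differential Galois group that kill all hypergeometric functions but not $f$. For reducible systems we find them in the unipotent radical. For irreducible systems we refine the argument of \cite{FJ}, which rests on Katz's computation of hypergeometric Galois groups \cite{katz} and on Goursat's lemma.

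To pass to numbers, we show that such elements also act on values. This comes from Beukers' theorem \cite{beukers} that an $E$-function vanishing at $1$ is divisible by $z-1$. Fischler and Rivoal used this theorem in the same way to transfer two other operations from $E$-functions to their values: conjugation of the coefficients \cite{FRliouville}, and decomposition according to the asymptotic expansion \cite{FRfield}.

\bigskip

Section~\ref{secsys} collects what we need about differential systems, and \S\ref{secval} treats the action on values. The two halves of the classification are proved in \S\S\ref{secneg} and~\ref{secpos}, and combined in \S\ref{secproofs}. Theorem~\ref{th1} follows from the computations of \S\ref{secex}. We end with some questions in \S\ref{secopen}.

\section{Differential systems}\label{secsys}

\subsection{Admissible systems}

Let $\theta=z\,d/dz$. A {\em system} is a differential system $\theta Y=AY$ with $A\in M_n(\C(z))$, taken up to gauge transformations in $\GL_n(\C(z))$. An operator defines a system through its companion matrix. The system $\zeta^*M$ has matrix $A(\zeta z)$, and $z^ae^{\rho z}$ stands for the system $\theta y=(a+\rho z)y$.

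\begin{defi}\label{defadm}
A system is {\em admissible} if:
\begin{itemize}
\item[$(i)$] it has a basis of meromorphic solutions at every point of $\C^\times$;
\item[$(ii)$] $0$ is at worst a regular singularity, with rational exponents;
\item[$(iii)$] over $\C((1/z))$ it is a direct sum of systems $e^{\rho z}\otimes R_\rho$, where the $\rho$ are distinct algebraic numbers and each $R_\rho$ is regular singular with rational exponents.
\end{itemize}
The numbers $\rho$, with multiplicity the rank of $R_\rho$, are its {\em rates}.
\end{defi}

Admissibility is preserved by subquotients, duals, tensor products, and $\zeta^*$ for $\zeta\in\Qbar^\times$. The admissible systems of rank one are the $z^ae^{\rho z}$ with $a\in\Q$ and $\rho\in\Qbar$. Polygonal systems are always understood to be admissible. If $V$ is polygonal, so are $V^*$ and $V\otimes z^a$.

By $(i)$, an admissible system can be written with $A\in M_n(\Laur)$; we call this a {\em smooth model}. A gauge transformation between two smooth models lies in $\GL_n(\Laur)$. Given a filtration by subsystems, there is a block triangular smooth model whose diagonal blocks are any prescribed smooth models of the graded pieces.

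We use the following results of Andr\'e \cite[Th\'eor\`emes 4.2 and 4.3]{andre} and Beukers \cite[Proposition 4.1]{beukers}.

\begin{theo}\label{thAB}
Let $f$ be an $E$-function.
\begin{itemize}
\item[$(i)$] The system of $L_f$ is admissible, and all solutions of $L_f$ are holomorphic at every point of $\C^\times$.
\item[$(ii)$] If $f(1)=0$, then $f(z)/(z-1)$ is an $E$-function.
\end{itemize}
\end{theo}

We refer to \cite{vdPS} for differential Galois theory. Given finitely many admissible systems, the germs at $1$ of their solutions generate a Picard--Vessiot extension of $\C(z)$. Let $G$ be its Galois group, $\fg$ the Lie algebra of $G$, and $\fu$ the Lie algebra of the unipotent radical of $G$. Subquotients of tensor constructions on the given systems correspond to representations of $G$, and we use the same letter for a system and for its space of solutions.

For such a system $V$, we denote by $G_V$, $\fg_V$ and $\fu_V$ the images of $G$, $\fg$ and $\fu$. Then $\fu_V$ is the Lie algebra of the unipotent radical of $G_V$, and both $\fg_V$ and $\fu_V$ are subsystems of $\End V$. Finally, $G$ contains the exponential torus at infinity. Its weights grade every representation of $G$ by the rates, compatibly with morphisms and tensor products.

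\begin{lem}\label{lemirr}
Let $V$ be an irreducible admissible system.
\begin{itemize}
\item[$(i)$] If all rates of $V$ are equal, then $V$ has rank one.
\item[$(ii)$] If $V$ has a simple rate, then $\fg_V$ acts irreducibly on $V$.
\end{itemize}
\end{lem}

\begin{proof}
$(i)$ A twist of $V$ is regular singular everywhere. Its Galois group is the Zariski closure of a cyclic monodromy group, so it is commutative.

$(ii)$ The fixed field of the identity component $G_V^0$ is a finite extension of $\C(z)$ unramified outside $0$ and $\infty$. Hence $G_V/G_V^0$ is cyclic, and its characters are systems $z^a$. The group $G_V^0$ acts semisimply on $V$. If it acts reducibly, its commutant contains an eigenvector of $G_V/G_V^0$ for a non-trivial character. This gives $V\simeq V\otimes z^a$ with $a\notin\Z$, which is impossible if some $R_\rho$ has rank one.
\end{proof}

In particular, an irreducible admissible system of rank two has distinct rates, so it has a twist which is polygonal with $k=1$.

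\subsection{Hypergeometric operators}

A {\em hypergeometric operator} is an operator
\begin{equation}\label{eqop}
Q(\theta)-\lambda z^kP(\theta),
\end{equation}
where $P$ and $Q$ are monic polynomials with rational roots, $k=\deg Q-\deg P\ge1$, and $\lambda\in\Qbar^\times$. Every series \eqref{eqhyp} is annihilated by such an operator. The system of \eqref{eqop} is admissible. Its rates are $0$, with multiplicity $\deg P$, and the $k$-th roots of $\lambda$. It is the pull-back under $x=z^k$ of a system over $\C(x)$ which is regular singular at $0$ and has irregularity $1$ at infinity.

\begin{lem}\label{lempoly}
A polygonal system $V$ is the system of a hypergeometric operator with the same integer $k$.
\end{lem}

\begin{proof}
Let $\zeta$ generate $\mu_k$, and let $A$ be a matrix of $V$. There is $R\in\GL_n(\C(z))$ such that $\theta R=A(z)R-RA(\zeta z)$. The product $R(z)R(\zeta z)\cdots R(\zeta^{k-1}z)$ is an automorphism of $V$, hence a constant scalar, and we may scale $R$ so that it equals $1$. By Hilbert's Theorem~90, $R(z)=B(z)^{-1}B(\zeta z)$ for some $B\in\GL_n(\C(z))$. After the gauge transformation $B$, the matrix of $V$ is a function of $x=z^k$.

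Thus $V$ is the pull-back of an irreducible system $H$ over $\C(x)$. This system extends to a connection on $\mathbb G_m$, regular singular at $0$. At infinity it has slope $1/k$ with multiplicity $k$, and all its other slopes are $0$. Its Euler characteristic is therefore $-1$. By Katz's theorem that an irreducible holonomic module on $\mathbb G_m$ with Euler characteristic $-1$ is hypergeometric \cite[Theorem 3.7.1]{katz}, $V$ is the system of an operator of the shape \eqref{eqop} with complex parameters. The roots of $Q$ and $P$ give exponents at $0$ and at infinity, so they are rational. Finally $\lambda$ is the $k$-th power of a rate, so it is algebraic.
\end{proof}

By Lemma~\ref{lemirr} $(ii)$, the system $H$ in this proof is not induced from a covering. So \cite[Theorem 3.6]{katz} applies to it, and gives the following.

\begin{theo}[Katz]\label{thkatz}
Let $V$ be polygonal of rank $N\ge2$. Then $[\fg_V,\fg_V]$ is $\fsl_N$, $\fso_N$ or $\fsp_N$, or else $k=6$ and it is one of
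$$
\fg_2,\quad \fso_7,\quad \fsl_3,\quad \fsl_2\times\fsl_2\times\fsl_2,\quad \fsl_2\times\fsp_4,\quad \fsl_2\times\fsl_4,\quad \fsl_3\times\fsl_3 .
$$
\end{theo}

We also need the structure of reducible hypergeometric operators.

\begin{lem}\label{lemW}
Let $W$ be the system of a hypergeometric operator.
\begin{itemize}
\item[$(i)$] Every constituent of $W$ is polygonal or of the form $z^a$.
\item[$(ii)$] There are subsystems $W_-\subset W_+\subset W$ such that $W_+/W_-$ is semisimple, and all constituents of $W_-$ and of $W/W_+$ are of the form $z^a$.
\item[$(iii)$] Every constituent of $\fu_W$ is polygonal or of the form $z^a$.
\end{itemize}
\end{lem}

\begin{proof}
$(i)$ Let $V$ be a constituent. If all its rates are zero, apply Lemma~\ref{lemirr} $(i)$. Otherwise let $\rho\ne0$ be a rate of $V$. For $\zeta\in\mu_k$, the system $\zeta^*V$ is a constituent of $\zeta^*W\simeq W$ with rate $\zeta\rho$. The non-zero rates of $W$ are simple, so $\zeta\rho$ is a rate of $V$ if and only if $\zeta^*V\simeq V$. These $\zeta$ form a subgroup of $\mu_k$, and $V$ is polygonal.

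$(ii)$ Write $W$ as the pull-back of a system $H$ over $\C(x)$. Irregularity at infinity is a non-negative integer, additive in exact sequences. Hence exactly one constituent $H_0$ of $H$ is irregular, and the others are of the form $x^a$. Pull back a composition series of $H$. The pull-back of $H_0$ is semisimple, because its Galois group is a normal subgroup of that of $H_0$.

$(iii)$ Refine the filtration in $(ii)$ so that all graded pieces other than $W_+/W_-$ have rank one. The algebra $\fu_W$ acts by zero on each graded piece. So each of its constituents occurs in $\Hom(A,B)$ for two different graded pieces $A$ and $B$. One of these is of the form $z^a$, and we conclude by $(i)$.
\end{proof}

\section{The action on values}\label{secval}

The following notation is used in this section and the next. We fix admissible systems $M$ and $W_1,\ldots,W_m$, with joint Galois group $G$. We let $N$ be the identity component of the subgroup that acts trivially on all the $W_i$. Its Lie algebra $\fn$ consists of the elements of $\fg$ that act by zero on all the $W_i$. The image $\fn_M$ of $\fn$ in $\fg_M$ is a $G$-stable ideal.

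\begin{prop}\label{propval}
Let $f$ be an $E$-function and $M$ the system of $L_f$. For each $i$, let $h_i$ be an $E$-function annihilated by an operator with system $W_i$. If $f(1)$ is algebraic over $\Qbar(h_1(1),\ldots,h_m(1))$, then
$$
(Xf)(1)=0\qquad\mbox{for all }X\in\fn_M .
$$
\end{prop}

\begin{proof}
Choose a polynomial $P$ with algebraic coefficients such that $P(h_1(1),\ldots,h_m(1),Y)$ is non-zero and vanishes at $Y=f(1)$. By Theorem~\ref{thAB} $(ii)$,
$$
P(h_1,\ldots,h_m,f)=(z-1)g
$$
for some $E$-function $g$, which lies in the Picard--Vessiot extension. Let $\sigma\in N$. It fixes the $h_i$. The germs $\sigma f$ and $\sigma g$ are solutions of $L_f$ and $L_g$, so they are holomorphic at $1$ by Theorem~\ref{thAB} $(i)$. Applying $\sigma$ and evaluating at $1$ gives
$$
P\big(h_1(1),\ldots,h_m(1),(\sigma f)(1)\big)=0 .
$$
The regular function $\sigma\mapsto(\sigma f)(1)$ thus takes finitely many values on the connected group $N$. It is constant, and its differential at the identity vanishes.
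\end{proof}

\section{The non-hypergeometric cases}\label{secneg}

We now show that $\fn_M$ is large in each of the cases (I), (II) and (III).

\subsection{Two constituents}

\begin{prop}\label{proptwo}
Let $0\to A\to M\to B\to0$ be a non-split exact sequence, with $A$ and $B$ irreducible and at least one of them of rank one. Then $\fu_M=\Hom(B,A)$. Moreover, either $\fu_M\subset\fn_M$, or $\Hom(B,A)$ is a constituent of $\fu_{W_i}$ for some $i$.
\end{prop}

\begin{proof}
The group $G_{A\oplus B}$ is reductive. The kernel of $G_M\to G_{A\oplus B}$ is a $G$-stable subspace of the irreducible representation $\Hom(B,A)$. If it were zero, $G_M$ would be reductive and the sequence would split. This proves the first assertion.

If $\fu_M\not\subset\fn_M$, then $\fu_M\cap\fn_M=0$ by irreducibility. So $\fu_M$ is a quotient of $\fu/(\fu\cap\fn)$, which embeds in $\bigoplus_i\fu_{W_i}$.
\end{proof}

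\subsection{Three constituents}

\begin{prop}\label{propthree}
Let $M$ be of type {\rm(III)}, with composition series $M_1\subset M_2\subset M$, and let the $W_i$ be systems of hypergeometric operators. Then $\fn_M$ contains $\Hom(M/M_2,M_1)$.
\end{prop}

\begin{proof}
Let $\rho_j$ be the rate of $\chi_j$, and put $r=\rho_1-\rho_2$ and $r'=\rho_2-\rho_3$. The numbers $r$, $r'$ and $r+r'$ are non-zero.

The composition series is unique, so neither $M_2$ nor $M/M_1$ splits. By Proposition~\ref{proptwo}, both components of the map
$$
\fu\longrightarrow\Hom(\chi_2,\chi_1)\oplus\Hom(\chi_3,\chi_2)
$$
are non-zero. The two summands are non-isomorphic characters of $G$, so the map is onto. Choose $X,Y\in\fu$, homogeneous of rates $r$ and $r'$, whose images generate the first and the second summand respectively. Then $[X,Y]$ acts on $M$ as a generator of $\Hom(M/M_2,M_1)$.

It remains to prove that $[X,Y]\in\fn$. Let $W$ be one of the $W_i$, with $W_\pm$ as in Lemma~\ref{lemW}. Every homogeneous vector of non-zero rate lies in $W_+$, we have $\fu W_+\subset W_-$, and the only rate of $W_-$ is $0$. Let $v\in W$ be homogeneous.
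\begin{itemize}
\item If $v$ has non-zero rate, then $Yv\in W_-$. So $XYv$ lies in $W_-$ and has rate $r$.
\item If $v$ has rate $0$, then $Yv\in W_+$. So $XYv$ lies in $W_-$ and has rate $r+r'$.
\end{itemize}
In both cases $XYv=0$. In the same way $YXv=0$.
\end{proof}

\subsection{Irreducible systems}

The next lemma is a classical consequence of Goursat's lemma; see \cite[\S1.8]{katz}.

\begin{lem}\label{lemgoursat}
Let $M$ and $M'$ be admissible of rank $n\ge3$, with Galois groups containing $\SL_n$. If the systems $\fsl(M)$ and $\fsl(M')$ are isomorphic, then $M'$ is a twist of $M$ or of $M^*$.
\end{lem}

\begin{proof}
Let $G$ be the joint Galois group. Taking traceless parts gives $G$-equivariant surjections from $\fg$ onto $\fsl(M)$ and $\fsl(M')$. They have the same kernel, namely the kernel of the action of $\fg$ on either of these isomorphic representations. We obtain a $G$-equivariant isomorphism of Lie algebras $\fsl(M)\to\fsl(M')$. Replacing $M$ with $M^*$ if necessary, it is conjugation by a linear isomorphism $M\to M'$. After this identification, the two actions of any $\sigma\in G$ induce the same conjugation on $\fsl(M')$, so they differ by a scalar. These scalars form a character of $G$, that is, an admissible system of rank one.
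\end{proof}

\begin{prop}\label{propirr}
Let $M$ have rank $n=3$ or $n\ge5$, with $\SL_n\subset G_M$, and let the $W_i$ be systems of hypergeometric operators. If no twist of $M$ is polygonal, then $\fsl(M)\subset\fn_M$.
\end{prop}

\begin{proof}
Assume that $\fsl(M)\not\subset\fn_M$, and let $\varphi:\fg\to\fsl(M)$ be the traceless part of the action. The ideal $\varphi(\fn)$ is zero, since otherwise $[\fn_M,\fn_M]=\fsl(M)$.

Let $\fk_1,\ldots,\fk_s$ be the kernels of the action of $\fg$ on the constituents of the $W_i$. Their intersection is nilpotent modulo $\fn$, so $\varphi$ kills it. If every $\varphi(\fk_j)$ were non-zero, hence equal to $\fsl(M)$, then $\varphi$ would map $[\fk_1,[\fk_2,\ldots,\fk_s]]$ onto $\fsl(M)$. This is absurd, as this bracket lies in the intersection. So $\varphi$ factors through $\fg_V$ for some constituent $V$, which is polygonal by Lemma~\ref{lemW} $(i)$.

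It follows that $\fsl_n$ is a simple factor of $[\fg_V,\fg_V]$, and that the system $\fsl(M)$ is a constituent of $\fg_V$. Theorem~\ref{thkatz} leaves two possibilities.

\medskip

In the first, $V$ has rank $n$ and $[\fg_V,\fg_V]=\fsl(V)$. Then $\fsl(V)\simeq\fsl(M)$, so $M$ is a twist of $V$ or $V^*$ by Lemma~\ref{lemgoursat}. Both are polygonal, a contradiction.

\medskip

In the second, $n=3$, $k=6$, and $[\fg_V,\fg_V]$ is $\fsl_3$ or $\fsl_3\times\fsl_3$. Let $\omega=e^{2i\pi/3}$. From $\omega^*V\simeq V$ we get $\omega^*\fg_V\simeq\fg_V$. So $\omega^*$ permutes the isomorphism classes of the constituents of rank $8$ of $\fg_V$. There are at most two of them and $\omega^3=1$, so each is fixed. Hence $\fsl(\omega^*M)\simeq\fsl(M)$.

Twist $M$ so that the sum of its rates is zero. By Lemma~\ref{lemirr} $(i)$ they are not all zero. Lemma~\ref{lemgoursat} shows that $\omega^*M$ is isomorphic to $M\otimes z^a$ or to $M^*\otimes z^a$, for some $a\in\Q$. In the latter case the three rates would be permuted by $-\omega$, which has order $6$; this is impossible. So $\omega^*M\simeq M\otimes z^a$, and the rates form one $\mu_3$-orbit. Taking determinants gives $3a\in\Z$.

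Let us prove that $a\in\Z$. If $A$ is a matrix of $M$, there is $R\in\GL_3(\C(z))$ such that $\theta R=(A(z)+a)R-RA(\omega z)$. Then $T(z)=R(z)R(\omega z)R(\omega^2z)$ satisfies $\theta T=(A+3a)T-TA$. So $z^{-3a}T$ is an automorphism of $M$, and $T=cz^{3a}$ with $c\in\C^\times$. On the other hand $T(\omega z)=R(z)^{-1}T(z)R(z)=T(z)$. Therefore $\omega^{3a}=1$, that is, $a\in\Z$.

Thus $\omega^*M\simeq M$, and this twist of $M$ is polygonal. This is again a contradiction.
\end{proof}

In rank three, the following lemma deals with the other Galois groups.

\begin{lem}\label{lemrankthree}
Let $M$ be an irreducible admissible system of rank three.
\begin{itemize}
\item[$(i)$] If $M$ is of type {\rm(I)}, then $\SL_3\subset G_M$ and no twist of $M$ is polygonal.
\item[$(ii)$] Otherwise $M$ is a twist of a polygonal system, or of $\Sym^2S$ with $S$ polygonal of rank two.
\end{itemize}
\end{lem}

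\begin{proof}
The rates of $M$ are not all equal, so one of them is simple. A twist of $M$ is polygonal with $k=1$ exactly when two rates coincide. A twist $M'$ is polygonal with $k=2$ or $3$ exactly when $\zeta^*M'\simeq M'$ for $\zeta$ of order $k$.

By Lemma~\ref{lemirr} $(ii)$, $[\fg_M,\fg_M]$ is $\fsl_3$ or $\fso_3$. In the first case $M^*$ is not a twist of $M$. In the second case $G_M$ lies in the normalizer $\C^\times\times\SO_3$ of $\fso_3$, so some twist $M'$ of $M$ has Galois group $\SO_3$, and $M^*$ is a twist of $M$. This proves $(i)$, and it remains to prove $(ii)$ in the second case.

Since $\C(z)$ is a $C_1$-field, $M'$ has a matrix in $\fso_3(\C(z))\simeq\fsl_2(\C(z))$ by \cite[Corollary 1.32]{vdPS}. So $M'\simeq\Sym^2S$ with $S$ irreducible of rank two. At a point $z_0\in\C^\times$, all products of two entries of solutions of $S$ are meromorphic. Hence the solutions are all meromorphic, or all become so after multiplication by $\sqrt{z-z_0}$. Tensoring $S$ with the square root of a suitable polynomial does not change $\Sym^2S$, and ensures condition $(i)$ of Definition~\ref{defadm}. Conditions $(ii)$ and $(iii)$ hold for $S$ too, because twice an exponent or a determining factor of $S$ is an exponent or a determining factor of $M'$. So $S$ is admissible, and one of its twists is polygonal.
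\end{proof}

\section{The hypergeometric cases}\label{secpos}

Let $\calL$ be the $\Laur$-module generated by $1$ and the series \eqref{eqhyp}. For $\rho\in\Qbar$, let $\calL_\rho=e^{\rho z}\calL$. These modules lie in the $\C$-span $\C\calH$ of $\calH$. Each $\calL_\rho$ contains $e^{\rho'z}$ for all $\rho'\in\Qbar$.

A tail of a series \eqref{eqhyp} is a monomial times such a series. Moreover $n+b=b\,(b+1)_n/(b)_n$ for $b>0$. It follows that $\calL$ is stable under multiplying or dividing the coefficient of $z^n$ by $n-a$, where $a\in\Q$, for all large $n$. In particular it is stable under $\theta$.

\begin{lem}\label{lemsolve}
Let $\theta Y=AY$ be a smooth model of a system $V$ which is polygonal or of the form $z^a$. Let $Y$ be a vector with entries in $\C((z))$, and put $B=\theta Y-AY$.
\begin{itemize}
\item[$(i)$] If the entries of $B$ are Laurent polynomials, then those of $Y$ lie in $\calL$. If $V=z^a$, then $Y$ is a Laurent polynomial.
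\item[$(ii)$] If $V=z^a$ and $B\in\calL$, then $Y\in\calL$.
\end{itemize}
\end{lem}

\begin{proof}
If $V=z^a$, both assertions follow by comparing coefficients. Let $V$ be polygonal. By Lemma~\ref{lempoly} we may take for $A$ the companion matrix, with respect to $\theta$, of an operator \eqref{eqop}. This operator maps the first entry $g=\sum c_nz^n$ of $Y$ to a Laurent polynomial. Hence $Q(n)c_n=\lambda P(n-k)c_{n-k}$ for large $n$. In each residue class modulo $k$, a tail of $g$ is therefore a constant multiple of a monomial times a series \eqref{eqhyp}. So $g\in\calL$. The other entries of $Y$ are $\theta g,\theta^2g,\ldots$, up to Laurent polynomials.
\end{proof}

\begin{prop}\label{proppos}
Let $M$ be an admissible system of one of the following kinds:
\begin{itemize}
\item[$(a)$] $M$ is a twist of a polygonal system;
\item[$(b)$] $M$ has two constituents $S$ and $\chi$, where $\chi$ has rank one and $S\otimes\chi^{-1}$ is polygonal;
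\item[$(c)$] $M$ has rank three and is not of type {\rm(I)}, {\rm(II)} or {\rm(III)}.
\end{itemize}
If $Y$ is a solution of a smooth model of $M$ with entries in $\C((z))$, then these entries lie in $\C\calH$.
\end{prop}

\begin{proof}
The conclusion does not depend on the smooth model, and it is unchanged by tensoring $M$ with $e^{\rho z}$. So case $(a)$ follows from Lemma~\ref{lemsolve} $(i)$.

In case $(b)$ we may assume that $\chi=z^a$ and that $S$ is polygonal. Use a block triangular model. If $\chi$ is the quotient, the corresponding entry of $Y$ is a Laurent polynomial, and Lemma~\ref{lemsolve} $(i)$ applies to the other entries. If $S$ is the quotient, the corresponding entries lie in $\calL$, and Lemma~\ref{lemsolve} $(ii)$ applies to the last one.

\medskip

We turn to $(c)$, and first let $M$ be irreducible. By Lemma~\ref{lemrankthree} and $(a)$, we may assume that $M=\Sym^2S\otimes z^a$ with $S$ polygonal. Then $z^{-a}Y$ is an eigenvector of the monodromy at $0$ in $\Sym^2S$. It is a linear combination of products of two eigenvectors of $S$, each product having the same eigenvalue as $z^{-a}Y$. This is clear if the monodromy of $S$ is diagonalizable; otherwise the only eigenline of $\Sym^2S$ is the square of that of $S$. An eigenvector of $S$ has the form $z^bY'$, where $Y'$ is a Laurent series solution of the polygonal system $S\otimes z^{-b}$. The entries of $Y'$ lie in $\calL$, so those of $Y$ lie in $\C\calH$.

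Next, let $M$ have constituents $S$ and $\chi$ of ranks $2$ and $1$. If $M$ is their direct sum, apply $(a)$ to each summand. Otherwise, since $M$ is not of type (II), $S\otimes\chi^{-1}$ is polygonal with $k=1$ or $k=2$, and $(b)$ applies.

\medskip

Finally, let $M$ have three constituents. It has a smooth model
$$
\theta y_1=\ell_1y_1+qy_2+sy_3,\qquad \theta y_2=\ell_2y_2+py_3,\qquad \theta y_3=\ell_3y_3,
$$
where $\ell_j=a_j+\rho_jz$ and $p,q,s\in\Laur$. The entry $y_3$ is a monomial times $e^{\rho_3z}$, or zero, so it lies in every $\calL_\rho$. Lemma~\ref{lemsolve} $(ii)$ gives $y_2\in\calL_{\rho_2}$, and Lemma~\ref{lemsolve} $(i)$ gives $y_2\in\calL_{\rho_3}$. By Lemma~\ref{lemsolve} $(ii)$ again, we have $y_1\in\calL_{\rho_1}$ as soon as $qy_2\in\calL_{\rho_1}$.

This last condition holds if $\rho_1\in\{\rho_2,\rho_3\}$, or if $q=0$. It also holds if $py_3=0$ or $\rho_2=\rho_3$, because $e^{-\rho_2z}y_2$ is then a Laurent polynomial. If $M$ has more than one composition series, then one of the two subquotients of rank two splits, and we may choose the model with $p=0$ or $q=0$.

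Since $M$ is not of type (III), one case is left: the rates are distinct, the composition series is unique, $y_3\ne0$, and $\chi_1\otimes\chi_3\simeq\chi_2\otimes\chi_2$. Shifting the $a_j$ by integers, we may assume that
$$
\ell_1-\ell_2=\ell_2-\ell_3=a+rz,\qquad r\ne0 .
$$
Adding Laurent polynomial multiples of $y_3$ to $y_2$, and of $y_2$ to $y_1$, changes $p$ and $q$ by arbitrary elements of the image of $\theta-a-rz$ on $\Laur$. This operator maps $z^j$ to $(j-a)z^j-rz^{j+1}$, so its cokernel has dimension one. The class of $p$ is non-zero, since the composition series is unique. We may therefore assume that $q=cp$ with $c\in\C$. Then
$$
w=y_1-\frac c2\,\frac{y_2^2}{y_3}\qquad\mbox{satisfies}\qquad\theta w=\ell_1w+sy_3 .
$$
Hence $w\in\calL_{\rho_1}$, and $y_1\in\C\calH$.
\end{proof}

\section{Proof of Theorems~\ref{th2} and~\ref{th3}}\label{secproofs}

Let $f$ be an $E$-function, and $M$ the system of $L_f$.

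\medskip

Assume first that $M$ is of one of the kinds listed in Proposition~\ref{proppos}. Choose a smooth model. There is a row vector $r$ of rational functions such that $Y\mapsto rY$ maps its solutions bijectively onto those of $L_f$. By Theorem~\ref{thAB} $(i)$, $r$ has no pole in $\C^\times$. The solution $Y$ with $rY=f$ is a rational transform of $(f,f',\ldots)$, so its entries lie in $\C((z))$. Hence $f\in\C\calH$. Applying a $\Qbar$-linear projection $\C\to\Qbar$ to the Laurent coefficients, we obtain $f\in\calH$.

\medskip

Assume now that we are in one of the remaining cases of the two theorems. Then $M$ has a unique irreducible subsystem $M_1$, which is the space of solutions of the unique monic irreducible right factor of $L_f$. We claim that, for any systems $W_1,\ldots,W_m$ of hypergeometric operators,
\begin{equation}\label{eqclaim}
M_1\subset\fn_M\,f .
\end{equation}
By minimality of $L_f$, the function $f$ lies in no proper subsystem of $M$.
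\begin{itemize}
\item In case (I) and in Theorem~\ref{th3} $(ii)$, we have $\fsl(M)\subset\fn_M$ by Lemma~\ref{lemrankthree} and Proposition~\ref{propirr}, and $\fsl(M)f=M$.
\item In case (II) and in Theorem~\ref{th3} $(i)$, the system $\Hom(M/M_1,M_1)$ is $S\otimes\chi^{-1}$ or its dual. It has rank at least two and is not polygonal. By Proposition~\ref{proptwo} and Lemma~\ref{lemW} $(iii)$, it is contained in $\fn_M$.
\item In case (III), Proposition~\ref{propthree} applies.
\end{itemize}
This proves \eqref{eqclaim}.

If $f$ were algebraic over $\calH$, its orbit under $N$ would be finite for a suitable choice of the $W_i$. We would then have $\fn_Mf=0$, contrary to \eqref{eqclaim}.

Finally, suppose that $f(\alpha)$ is algebraic over $\Ehyp$, with $\alpha\in\Qbar^\times$. Our assumptions are unchanged if $f(z)$ is replaced with $f(\alpha z)$, so we may take $\alpha=1$. Absorbing the evaluation points into the parameters $\lambda$, we see that $f(1)$ is algebraic over $\Qbar(h_1(1),\ldots,h_m(1))$ for some series $h_i$ of the form \eqref{eqhyp}. By Proposition~\ref{propval} and \eqref{eqclaim}, all elements of $M_1$ vanish at $1$. So $1$ is a singularity of the irreducible right factor of $L_f$. This completes the proof of both theorems. \qed

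\bigskip

Fres\'an and Jossen ask which simple three-dimensional objects of their category of $E$-modules lie in the subcategory generated by hypergeometric ones. These objects are admissible by Andr\'e's theorem, so the answer is contained in the following statement.

\begin{coro}\label{coroFJ}
Let $M$ be an irreducible admissible system of rank three. If $M$ is not of type {\rm(I)}, it is a twist of the system of a hypergeometric operator, or of the symmetric square of such a system. If $M$ is of type {\rm(I)}, each of its non-zero solutions has an entry which is transcendental over the differential field generated over $\C(z)$ by the solutions of all hypergeometric operators.
\end{coro}

\begin{proof}
The first assertion follows from Lemmas~\ref{lemrankthree} $(ii)$ and~\ref{lempoly}. For the second, Lemma~\ref{lemrankthree} $(i)$ and Proposition~\ref{propirr} give $\fsl(M)\subset\fn_M$ for any choice of the $W_i$. So every non-zero solution has an infinite orbit under $N$.
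\end{proof}

\section{Explicit examples and proof of Theorem~\ref{th1}}\label{secex}

\subsection{Ap\'ery-like sequences}

The integer sequences $u_n=\sum_k\binom nk^2\binom{n+k}k$ and $u_n=\sum_k\binom nk^3$ satisfy
$$
(n+1)^2u_{n+1}=(an^2+an+b)u_n-cn^2u_{n-1},
$$
with $(a,b,c)=(11,3,-1)$ and $(7,2,-8)$ respectively; see \cite{zagier}. The $E$-function $f(z)=\sum u_nz^n/n!$ is annihilated by
$$
L=\theta^3-z(a\theta^2+a\theta+b)+cz^2(\theta+1).
$$
A direct computation gives
$$
\frac{L(z^se^{\rho z})}{z^se^{\rho z}}=(\rho^3-a\rho^2+c\rho)z^3+(s+1)(3\rho^2-2a\rho+c)z^2+O(z).
$$
So the rates are the three distinct roots of $\rho^3-a\rho^2+c\rho$, and the formal solutions at infinity are of the form $e^{\rho z}z^{-1}(1+O(1/z))$.

The exponents of $L$ at $0$ are all zero, and $L$ has no other finite singularity. A right factor of order one would therefore give a solution $p(z)e^{\rho z}$ with $p$ a polynomial, which would have degree $-1$. This is absurd. The adjoint of $L$ with respect to $dz/z$ is, up to sign, the same operator with $(a,b)$ replaced by $(-a,-b)$. So there is no left factor of order one either, and $L$ is irreducible.

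The rates are $0$, $(11\pm5\sqrt5)/2$ in the first case, and $0$, $8$, $-1$ in the second. They are real and not in arithmetic progression. So we are in case (I), and $f(\alpha)$ is transcendental over $\Ehyp$ for all $\alpha\in\Qbar^\times$.

\subsection{An inhomogeneous equation of order two}

Let $L=z\frac{d^2}{dz^2}+(1-6z)\frac d{dz}+(z-3)$, and let $f=\sum u_nz^n/n!$ satisfy $Lf=1$ and $f(0)=0$. Then $u_1=1$ and $(n+1)u_{n+1}=3(2n+1)u_n-nu_{n-1}$ for $n\ge1$. Hence
$$
\sum_{n=0}^\infty u_nx^n=\frac1{\sqrt{1-6x+x^2}}\int_0^x\frac{dt}{\sqrt{1-6t+t^2}} .
$$
This is a $G$-function, so $f$ is an $E$-function.

The system $S$ of $L$ is that of $e^{3z}J_0(2i\sqrt2\,z)$. Like Bessel's equation of order zero, it is irreducible, and its rates are $3\pm2\sqrt2$. The equation $Ly=1$ has no rational solution. Indeed, such a $y$ could have a pole only at $0$. A pole of order $j\ge1$ would give $Ly$ a pole of order $j+1$, while a non-zero polynomial $y$ gives $\deg Ly=1+\deg y$.

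So the system of $\frac d{dz}\circ L$ is a non-split extension of the trivial system by $S$, and it is the system of $L_f$. The rates of $S$ are neither zero nor opposite, so we are in case (II). Therefore $f(\alpha)$ is transcendental over $\Ehyp$ for all $\alpha\in\Qbar^\times$.

\subsection{A Gaussian integral over a triangle}

The $E$-function
$$
f(z)=\int_0^zt^{-1/2}e^{-t}\int_0^ts^{-1/2}e^{-2s}\,ds\,dt
$$
satisfies $f(1)=4\iint_{0\le y\le x\le1}e^{-x^2-2y^2}dx\,dy$. Together with $1$ and $\int_0^zt^{-1/2}e^{-t}dt$, it spans the solutions of an operator of order three with successive constituents $1$, $z^{1/2}e^{-z}$ and $e^{-3z}$.

For $c\neq0$, it is classical that $z^{-1/2}e^{-cz}$ has no primitive in $\C(z)z^{-1/2}e^{-cz}$. So neither subquotient of rank two splits. The composition series is unique, and the operator is $L_f$. The rates $0$, $-1$, $-3$ are distinct and not in arithmetic progression, so we are in case (III). The irreducible right factor is $d/dz$, and $f(\alpha)$ is transcendental over $\Ehyp$ for all $\alpha\in\Qbar^\times$.

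\subsection{Integrals of the Bessel function}

For an integer $m\ge1$, let $F_m(z)=\int_0^ze^{mt}J_0(t)\,dt$. Let $S_m$ be the system of $e^{mz}J_0(z)$; it is irreducible, with rates $m\pm i$. The primitives of its solutions form a system $M_m$, with an exact sequence
$$
0\longrightarrow\C\longrightarrow M_m\longrightarrow S_m\longrightarrow0 .
$$

Suppose that this sequence splits. Then there are $u,v\in\C(z)$ such that $(e^{mz}(uw+vw'))'=e^{mz}w$ for all solutions $w$ of $w''+w'/z+w=0$. This means that $u=-v'-mv+v/z$ and
$$
\Big(\frac d{dz}+m\Big)\Big(\frac d{dz}+m-\frac1z\Big)v+v=-1 .
$$
So $v\neq0$, and $v$ has no pole in $\C^\times$. If $v\sim cz^j$ at $0$ with $j\le0$, the left-hand side is equivalent to $(j-1)^2cz^{j-2}$, which is impossible. Hence $v$ is a polynomial of positive degree. But then the left-hand side is equivalent to $(m^2+1)v$ at infinity, which is also impossible. So the sequence does not split, and $M_m$ is the system of $L_{F_m}$.

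Assume that $F_m(1)$ is algebraic over $\Ehyp[F_1(1),\ldots,F_{m-1}(1)]$. Take $M=M_m$, and let the $W_i$ be $M_1,\ldots,M_{m-1}$ together with the systems of sufficiently many hypergeometric operators. By Proposition~\ref{proptwo}, $\fu_{M_j}=S_j^*$ has rates $-j\pm i$. So $\fu_{M_m}$ is not polygonal, and it is not isomorphic to $\fu_{M_j}$ for $j<m$.

Proposition~\ref{proptwo} and Lemma~\ref{lemW} $(iii)$ now give $\Hom(S_m,\C)\subset\fn_M$. Hence $XF_m=1$ for some $X\in\fn_M$, contrary to Proposition~\ref{propval}. The numbers $F_m(1)$ are therefore algebraically independent over $\Ehyp$, and Theorem~\ref{th1} is proved. \qed

\section{Open questions}\label{secopen}

Theorem~\ref{th3} covers only part of the classification in order four and above. For irreducible systems, the isomorphisms $\fsl_4\simeq\fso_6$ and $\fsp_4\simeq\fso_5$ create new cases, in which the Galois group of $f$ could be a finite covering of a hypergeometric one. Is there an $E$-function which is algebraic over $\calH$ without belonging to it? By Theorem~\ref{th2} there is none of order three.

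\bigskip

One may also enlarge $\Ehyp$ by other constants. By Theorem~\ref{th1}, adjoining $r$ complex numbers makes at most $r$ of the integrals $\int_0^1e^{mt}J_0(t)\,dt$ algebraic. Our method says nothing about an individual integral in this situation, because Proposition~\ref{propval} applies only to values of $E$-functions. Is $\int_0^1e^tJ_0(t)\,dt$ transcendental over $\Ehyp[\pi]$?

\bigskip

\noindent Keywords: $E$-functions, Siegel's problem, Hypergeometric series, Differential Galois groups, Special values

\bigskip

\noindent MSC 2020: 11J91, 33C20, 34M15, 12H05

\end{document}
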